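\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{open}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\For}{\mathbf F}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title{The Sandpile Torsor of an Infinite Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rotor-routing makes the spanning trees of a finite rooted ribbon graph a torsor for its sandpile group. We prove that this structure survives in infinite volume. On a unimodular ribbon graph of bounded degree with three-dimensional isoperimetry, rotor-routing extends to an action of the compact sandpile group on the wired uniform spanning forest, and this action is simply transitive up to null sets. The result covers every transient Cayley graph with any stationary ribbon structure, and it allows Eulerian digraphs.

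By a related argument, we show that the homoclinic map of a critical acyclic sandpile is one-to-one almost everywhere. This answers questions of Lind--Schmidt and of Hayes.
\end{abstract}

\maketitle

\section{Introduction}

The spanning trees of a finite graph are equinumerous with the elements of its \emph{sandpile group}. Once a root and a ribbon structure are chosen, \emph{rotor-routing} explains this equality by a simply transitive action of the group on the trees \cite{HLMPPW}. Such actions are called \emph{sandpile torsors}, and much recent work asks how canonical they are. On plane graphs, the rotor-routing torsor is independent of the root \cite{CCG}, and it is essentially the only one that is consistent with deletion and contraction \cite{GM}. Ding, McDonough, T\'othm\'er\'esz, and Yuen \cite{DMTY} proved the same consistency for the torsors of \cite{BBY} on all regular matroids.

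Consistency says that the group-like structure on trees persists when the graph shrinks. We ask whether it persists when the graph grows to infinity, taking the root with it. Both ingredients have well-known limits. Uniform spanning trees converge to the \emph{wired uniform spanning forest} \cite{BLPS}. The sandpile group becomes the compact group of functions that are harmonic modulo $1$, also known as the \emph{harmonic model}.

There is evidence that the two limits remain related. They have equal entropy on $\Z^d$ \cite{BP,So} and on Cayley graphs of residually finite groups \cite{BL}. Chan \cite{Ch} showed that routing a chip to infinity preserves the law of the forest when its trees have one end. On the side of chip configurations, addition operators were constructed in \cite{JR}, and maps onto the harmonic model in \cite{SV}. With dissipation, the recurrent configurations form a compact group \cite{MRS}.

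None of these results gives simple transitivity. Neither does an abstract isomorphism between the forest and the harmonic model, such as Ornstein theory supplies on $\Z^d$ \cite{BP,RS}, since it has no relation to rotor-routing. The difficulty is that the boundary of a large finite graph may hold information which the limiting forest remembers and the limiting group forgets. We show that this does not happen.

\subsection{Statement of the Main Theorems}

A \emph{ribbon graph} $G=(V,E)$ is an infinite, weakly connected, loopless directed multigraph with a cyclic order on the edges leaving each vertex. An undirected edge counts as two opposite directed edges. Fix constants $D,c>0$. We call $G$ \emph{admissible} if
\begin{itemize}
\item each vertex $v$ has equal indegree and outdegree $d_v\le D$, and
\item at least $c|A|^{2/3}$ edges leave each finite set $A\subset V$.
\end{itemize}
A Cayley digraph is admissible (for some $D,c$) unless the group is virtually $\Z^k$ with $k\le2$ \cite{Gr,CS}.

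Put $\T=\R/\Z$ and $\Delta x(v)=d_vx(v)-\sum_{w\to v}x(w)$. The \emph{sandpile group} is
\[S(G):=\{x\in\T^V:\Delta x=0\}.\]
For a finite graph with a sink, the map $\Delta^{-1}$ identifies the usual group $\Z^V/\Delta\Z^V$ with this one. Accordingly, the class of a chip at $v$ is $[v]:=g(v,\cdot)\bmod 1$, where $g$ is the Green function.

Let $\For(G)$ be the set of spanning forests oriented toward infinity, and let $\mu$ be the wired uniform measure on it. Let $a_v\rho$ be the forest left behind when a chip is rotor-routed from $v$ to infinity in the forest $\rho$.

\begin{thmx}\label{thm:A}
Let $G$ be an admissible unimodular random ribbon graph. Almost surely, there are a coset $X$ of $S(G)$ in $\T^V$ and an explicit measurable map $\Phi:\For(G)\to X$ with the following properties.
\begin{enumerate}
\item $\Phi(a_v\rho)=\Phi(\rho)+[v]$ for every $v\in V$ and $\mu$-almost every $\rho$.
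\item $\Phi$ sends $\mu$ to the Haar measure of $X$.
\item $\Phi$ is one-to-one on a set of full measure.
\end{enumerate}
Thus $s\cdot\rho:=\Phi^{-1}(s+\Phi(\rho))$ extends rotor-routing to an action of $S(G)$ on $(\For(G),\mu)$ which is simply transitive up to null sets.
\end{thmx}

The conclusion concerns an individual ribbon graph, which need not have any symmetry. Examples include $\Z^3$ with independent random cyclic orders, and unimodular Galton--Watson trees with degrees between $3$ and $D$.

Our second theorem concerns chip configurations. Let $\Gamma$ be a countable group, let $d\ge2$, and suppose that no nonempty product of the elements $s_1,\dots,s_d\in\Gamma$ equals $1$. Choose signs $\epsilon_i$ and put $f=d-\sum_i\epsilon_is_i\in\Z\Gamma$. We write convolution as a product.

\begin{thmx}\label{thm:B}
Suppose that $\xi\in\ell^2(\Gamma,\R)$ satisfies $f\xi=\xi f=1$. Give $\{0,\dots,d-1\}^\Gamma$ the uniform product measure. Then the homoclinic map
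\[y\longmapsto \bigl(y-\tfrac{d-1}2\bigr)\xi \bmod 1\]
is one-to-one on a set of full measure. It sends the product measure to Haar measure on a coset of $\{x\in\T^\Gamma:xf=0\}$.
\end{thmx}

This map was constructed by Hayes \cite{Ha}. For odd $d$ he identified its image measure and suggested that it should be injective. Lind and Schmidt \cite[Section 8]{LS} posed the injectivity problem for $f=2-a-b$ over the free group. The dissipative case, in which the leading coefficient exceeds $d$, is treated in \cite{LS,LL}.

To prove Theorem~\ref{thm:A}(3), we sample two forests independently given the value of $\Phi$. They differ by a signed number of rotor steps at each vertex. Mass transport shows that the positive and negative steps can never interact. On the other hand, the law of the pair is invariant under adding chips and under finite changes, and we use these operations to force an interaction.

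\subsection{Organization and Conventions}

Section~\ref{sec:background} contains the background, the construction of $\Phi$, and the proofs of parts (1) and (2) of Theorem~\ref{thm:A}. Section~\ref{sec:cases} lists consequences. In Section~\ref{sec:pair} we describe how a chip acts on a pair of forests, and in Section~\ref{sec:proof} we deduce part (3). Section~\ref{sec:B} proves Theorem~\ref{thm:B}, and Section~\ref{sec:open} poses some questions.

Constants $C$ depend only on $D$ and $c$. The symbol $\Lambda$ denotes a finite set increasing to the whole vertex set. We write $\vee$ and $\wedge$ for pointwise maximum and minimum, and $n_\pm=(\pm n)\vee0$.

\section{Background and Notation}\label{sec:background}

\subsection{The Green Function and the Sandpile Group}

The transpose of $\Delta$ is $\Delta^*\varphi(v)=\sum_{v\to w}(\varphi(v)-\varphi(w))$. Define
\[\En(\varphi):=\tfrac12\sum_{v\to w}(\varphi(v)-\varphi(w))^2,\]
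where the sum is over all edges. Since indegrees equal outdegrees, every finitely supported $\varphi$ satisfies $\En(\varphi)=\langle\varphi,\Delta^*\varphi\rangle$ and $\sum_v\Delta^*\varphi(v)=0$.

Let $d_zg_\Lambda(v,z)$ be the expected number of visits to $z$ by the directed simple random walk from $v$ before it leaves $\Lambda$. The matrix $g_\Lambda$ is the inverse of the restriction of $\Delta^*$ to $\Lambda$. Its increasing limit is $g$.

\begin{lemma}\label{lem:green}
The rows and columns of $g$ have $\ell^6$-norm at most $C$, and in particular they tend to zero at infinity. If $p$ is finitely supported, then
\[\En\Bigl(\sum_zp(z)g(\cdot,z)\Bigr)\le C\|p\|_{6/5}^2.\]
\end{lemma}
\begin{proof}
Summing the isoperimetric inequality over level sets gives $\|\varphi\|_{3/2}\le C\sum_{v\to w}|\varphi(v)-\varphi(w)|$ for finitely supported $\varphi$. Applying this to $\varphi^4$ gives the Sobolev inequality $\|\varphi\|_6^2\le C\En(\varphi)$. For $\varphi=g_\Lambda p$ we have
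\[\En(\varphi)=\langle\varphi,p\rangle\le\|\varphi\|_6\|p\|_{6/5}.\]
Hence both $\En(\varphi)$ and $\|\varphi\|_6^2$ are at most $C\|p\|_{6/5}^2$. Now apply Fatou's lemma. For the rows, reverse all edges.
\end{proof}

It follows that $\Delta^*g(\cdot,z)=\delta_z$ and $\Delta g(v,\cdot)=\delta_v$, so $[v]\in S(G)$. The next lemma is a variant of \cite[Theorem 4.1]{BL}.

\begin{lemma}\label{lem:dense}
The classes $[v]$ generate a dense subgroup of $S(G)$.
\end{lemma}
\begin{proof}
A character of $\T^V$ is a finitely supported function $b:V\to\Z$. If it kills every $[v]$, then $\varphi=\sum_zb(z)g(\cdot,z)$ is integer valued. It tends to zero, so it is finitely supported. Since $b=\Delta^*\varphi$, the character kills $S(G)$.
\end{proof}

\subsection{Unimodularity}

A random rooted marked graph $(G,o)$ is \emph{unimodular} if it obeys the mass transport principle
\[\E\sum_zF(G,o,z)=\E\sum_zF(G,z,o)\]
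for all measurable isomorphism-invariant $F\ge0$. Adding random marks by an isomorphism-invariant rule that ignores the root preserves unimodularity. A property that holds almost surely at the root holds almost surely at every vertex. See \cite{AL} for these facts.

The matrix $P=I-\Delta^*/D$ is doubly stochastic, and so is $p_k=\frac1k\sum_{j<k}P^j$. Since $\sum_jP^j=Dg$, the entries of $p_k$ are at most $C/k$. Hence, uniformly in $G$,
\begin{equation}\label{eq:pk}
\|p_k(o,\cdot)\|_2\le\|p_k(o,\cdot)\|_{6/5}\longrightarrow0.
\end{equation}

\begin{lemma}\label{lem:average}
Let $A,A'$ be vertex sets recorded in the marks of a unimodular admissible graph. Suppose that with positive probability both are nonempty. Then
\[\lim_{k\to\infty}\E\Bigl[1_A(o)\sum_zp_k(o,z)1_{A'}(z)\Bigr]>0.\]
In particular, with positive probability there is a directed path from $A$ to $A'$.
\end{lemma}
\begin{proof}
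By mass transport, moving the root according to $P$ defines a contraction on $L^2$. A fixed vector $F$ satisfies $\E\sum_zP(o,z)|F(G,z)-F(G,o)|^2=0$, so it does not depend on the root. Let $\mathcal I$ be the $\sigma$-algebra of root-independent events. By the mean ergodic theorem, the limit is $\E[\Pr(o\in A\mid\mathcal I)\Pr(o\in A'\mid\mathcal I)]$. Each factor is almost surely positive when the corresponding set is nonempty.
\end{proof}

\subsection{Rotors and Tours}

Number the edges leaving $v$ in cyclic order as $e_v(j)$, for $j\in\Z/d_v\Z$. If no numbering is given, choose the edges $e_v(0)$ independently and uniformly. We regard the numbering as part of $G$. Let $v^j$ be the head of $e_v(j)$.

A function $h:V\to\Z$ determines a \emph{rotor} $e_v(h(v))$ at each vertex. A \emph{forest} is a function $\rho$ with $0\le\rho(v)<d_v$ whose rotors contain no directed cycle. Following the rotors of a forest from $v$ gives an infinite simple path, the \emph{$\rho$-ray} from $v$. The \emph{past} of $w$ is the set of vertices whose rays contain $w$.

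Think of $h(v)$ as a count of the steps taken at $v$, and define the net outflow
\[\partial h:=\sum_v\sum_{j=1}^{h(v)}(\delta_v-\delta_{v^j}),\]
where $\sum_{j=1}^k$ means $-\sum_{j=k+1}^0$ if $k<0$. Writing $dq$ for the function $v\mapsto d_vq(v)$, we have $\partial(h+dq)=\partial h+\Delta q$. We also have the following monotonicity:
\begin{equation}\label{eq:mono}
h\le N\text{ and }h(z)=N(z)\quad\Longrightarrow\quad\partial h(z)\ge\partial N(z).
\end{equation}
Indeed, the difference counts the pairs $(v,j)$ with $h(v)<j\le N(v)$ and $v^j=z$.

The \emph{rotor walk} from $v$ in $h$ starts with $h_0=h$ and $z_0=v$. At each step it sets $h_{i+1}=h_i+\delta_{z_i}$ and moves along the new rotor at $z_i$ to $z_{i+1}$. Thus
\[\partial h_i=\partial h+\delta_v-\delta_{z_i}.\]
The \emph{odometer} $\omega$ counts the steps taken at each vertex. The walk leaves every finite set, because if it visits a vertex infinitely often, then it does the same for every out-neighbor. The rotor at a visited vertex records the last exit from it. So at any time, the rotors lead from each previously visited vertex to the current position.

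Suppose that $h\le N$ and $\partial h=\partial N$. The \emph{tour of $h$ from $v$ under $N$} is the rotor walk, stopped at the first time $i\ge0$ for which $h_i(z_i)=N(z_i)$. The next lemma is a form of the least action principle; compare \cite{FL}.

\begin{lemma}\label{lem:tour}
Throughout the tour, $h_i\le N$. If the tour stops at time $i$, then $z_i=v$ and $\partial h_i=\partial h$. The tour is unchanged if $N$ is replaced by any $N'$ with $h\le N'\le N$, $\partial N'=\partial h$, and $N'(v)=N(v)$.
\end{lemma}
\begin{proof}
The first claim follows from the stopping rule. At the stopping time, \eqref{eq:mono} gives $\delta_v(z_i)-1\ge0$, which proves the second. Applied to $N$ and $N'$, it shows that both tours stop at the first time that $z_i=v$ and $h_i(v)=N(v)$.
\end{proof}

\subsection{The Wired Spanning Forest}

Let $\For_\Lambda$ be the set of acyclic choices of rotors on $\Lambda$, and let $\mu_\Lambda$ be the uniform measure on it. By the matrix-tree theorem, $|\For_\Lambda|$ is the determinant of $\Delta^*$ restricted to $\Lambda$. Prescribing $\rho(v)=j_v$ replaces row $v$ by $\delta_v-\delta_{v^{j_v}}$. Multiplying by $g_\Lambda$, we obtain a directed version of the transfer current formula of \cite{BP}:
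\begin{equation}\label{eq:det}
\mu_\Lambda\bigl(\rho(v)=j_v\text{ for all }v\in W\bigr)=\det\bigl[g_\Lambda(v,w)-g_\Lambda(v^{j_v},w)\bigr]_{v,w\in W}.
\end{equation}
Hence $\mu_\Lambda$ converges weakly to a measure $\mu$ on $\For(G)$, which satisfies \eqref{eq:det} with $g$ in place of $g_\Lambda$.

Under $\mu_\Lambda$, the ray from $v$ is the loop-erasure of a random walk stopped on leaving $\Lambda$ \cite{Wi}. Therefore, under either $\mu_\Lambda$ or $\mu$,
\begin{equation}\label{eq:ray}
\Pr(z\text{ lies on the ray from }v)\le Dg(v,z).
\end{equation}

\begin{lemma}\label{lem:var}
If $|\psi_v|\le b_v$ and $b$ is finitely supported, then $\Var_\mu\sum_v\psi_v(\rho(v))\le C\sum_vb_v^2$.
\end{lemma}
\begin{proof}
Put $k(v,w)=\sum_j|g(v,w)-g(v^j,w)|$. By \eqref{eq:det}, the covariance of the terms at $v\ne w$ has absolute value at most
\[b_vb_wk(v,w)k(w,v)\le\tfrac12\bigl(b_w^2k(v,w)^2+b_v^2k(w,v)^2\bigr).\]
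Lemma~\ref{lem:green} gives $\sum_vk(v,w)^2\le2D\,\En(g(\cdot,w))\le C$.
\end{proof}

A \emph{patch} replaces one specified pattern of rotors on a finite set $W$ by another. Its domain is the set of forests that display the first pattern and remain forests after the replacement.

\begin{lemma}\label{lem:patch}
A patch is a $\mu$-preserving bijection from its domain onto its image.
\end{lemma}
\begin{proof}
This is clear for $\mu_\Lambda$. Membership in the domain or image is determined by the pattern on $W$ and by where, if anywhere, the rays from the neighbors of $W$ first enter $W$. Such a ray can leave a ball $B$ and then enter $W$ only if the underlying random walk does so. By Lemma~\ref{lem:green}, the probability of this tends to zero as $B$ grows, uniformly in $\Lambda$. The same bound holds under $\mu$, since the event is open. So the domain and image are uniformly approximated by cylinder events, and the statement passes to the limit.
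\end{proof}

For undirected graphs, the next lemma is known \cite{BLPS,LMS}. It implies that the unoriented forest determines its orientation. The idea of joining two lines is borrowed from \cite{Hu}.

\begin{lemma}\label{lem:past}
If $G$ is unimodular, then almost surely every vertex has finite past.
\end{lemma}
\begin{proof}
Let $A$ be the set of vertices with infinite past. Each vertex of $A$ has its parent in $A$ and at least one child in $A$. By mass transport, it has exactly one child in $A$. So $A$ is a disjoint union of bi-infinite lines.

Suppose that $A$ is nonempty with positive probability, and apply Lemma~\ref{lem:average} with $A'=A$. By \eqref{eq:ray}, \eqref{eq:pk}, and H\"older's inequality, the contribution of pairs $o,z$ on the same line tends to zero. Hence with positive probability there is a simple directed path from one line to another whose interior avoids $A$. Point the rotors along this path. The result is a forest in which the endpoint of the path has two children with infinite past. This contradicts Lemma~\ref{lem:patch}.
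\end{proof}

From now on $G$ is unimodular and admissible, and assertions about a fixed graph hold for almost every $G$. For undirected graphs, the stationarity in the following lemma is a theorem of Chan \cite{Ch}.

\begin{lemma}\label{lem:chip}
The odometer of the walk from $v$ satisfies $\E_\mu\,\omega(w)\le d_wg(v,w)$. The map $a_v\rho:=(\rho+\omega)\bmod d$ preserves $\mu$.
\end{lemma}
\begin{proof}
Routing a chip until it leaves $\Lambda$ is a permutation $\rho\mapsto\rho_1$ of $\For_\Lambda$ \cite[Lemma 3.10]{HLMPPW}. Write $\rho+\omega=\rho_1+dq$. Then $\partial\rho_1-\partial\rho+\Delta q=\delta_v$ on $\Lambda$. Averaging gives $\E q=g_\Lambda(v,\cdot)$ and $\E\omega(w)=d_wg_\Lambda(v,w)$. The walk up to its exit from a fixed ball depends on finitely many rotors, so the stated bound follows.

For the same reason, it suffices to prove the following for each $w$. The $\mu_\Lambda$-probability that the walk visits $w$ after leaving a ball $B$ tends to zero when first $\Lambda$ and then $B$ increases to $V$.

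By induction on time, every cycle of rotors contains the current position of the chip. So at the first such visit, the rotors off $w$ form an element $F\in\For_{\Lambda\setminus w}$. The \emph{basin} of $F$, meaning the set of vertices that lead to $w$, includes all visited vertices. Hence it is not contained in $B$. The pair consisting of $F$ and the rotor at $w$ determines $\rho_1$, and therefore $\rho$. So the probability in question is at most
\[D\,\#\{F\in\For_{\Lambda\setminus w}:\text{the basin of $F$ is not contained in }B\}\big/|\For_\Lambda|.\]

Fix $\varepsilon>0$ and a simple directed path $\pi$ from $w$ to a vertex $z$ with $g(z,w)<\varepsilon$. We have $|\For_{\Lambda\setminus w}|=g_\Lambda(w,w)|\For_\Lambda|$. By \cite{Wi}, a proportion $g_\Lambda(z,w)/g_\Lambda(w,w)$ of these forests have $z$ in the basin. They contribute at most $D\varepsilon$.

For any other $F$, point the rotors along $\pi$ up to its first vertex outside the basin. This gives an element of $\For_\Lambda$ in which the whole basin lies in the past of a vertex of $\pi$. The map is at most $D^{|\pi|}$-to-one. The event that the past of some vertex of $\pi$ leaves $B$ is a cylinder event. By Lemma~\ref{lem:past}, its $\mu$-probability tends to zero as $B$ grows.
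\end{proof}

\subsection{The Map $\Phi$}

For finitely supported $\varphi$, we have
\[\langle\varphi,\partial\rho\rangle=\sum_v\sum_{j=1}^{\rho(v)}\bigl(\varphi(v)-\varphi(v^j)\bigr).\]
By Lemma~\ref{lem:var}, its variance is at most $C\En(\varphi)$. Thus $\varphi\mapsto\langle\varphi,\partial\rho-\E_\mu\partial\rho\rangle\in L^2(\mu)$ extends, with the same bound, to limits in energy of finitely supported functions. The function $g(\cdot,z)$ is such a limit, since $\varphi_{z,\varepsilon}:=(g(\cdot,z)-\varepsilon)_+$ converges to it in energy by dominated convergence.

\begin{defn}
Taking limits in $L^2(\mu)$, set
\[u_\rho(z):=\lim_{\varepsilon\to0}\langle\varphi_{z,\varepsilon},\partial\rho-\E_\mu\partial\rho\rangle,\qquad\Phi(\rho):=u_\rho\bmod1.\]
\end{defn}

By linearity, $\Delta u_\rho=\partial\rho-\E_\mu\partial\rho$. So $\Phi$ takes values in the coset
\[X:=\{x\in\T^V:\Delta x=-\E_\mu\partial\rho\bmod1\}.\]

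\begin{lemma}\label{lem:rule}
Let $\rho_1$ be obtained from $\rho$ by $a_v$ or by a patch. Write $\rho+\tau=\rho_1+dq$, where $\tau$ is the odometer in the first case and is finitely supported in the second. Put $b=\partial(\rho+\tau)-\partial\rho$, so that $b=\delta_v$ in the first case. Then almost surely
\[u_{\rho_1}=u_\rho+\sum_wb(w)g(w,\cdot)-q.\]
\end{lemma}
\begin{proof}
Pair $\partial\rho_1-\partial\rho=b-\Delta q$ with $\varphi_{z,\varepsilon}$. The operation preserves measure, so the left side converges in probability to $u_{\rho_1}(z)-u_\rho(z)$.

On the right, $\Delta^*\varphi_{z,\varepsilon}=\delta_z-\kappa_\varepsilon$, where $\kappa_\varepsilon=\Delta^*(g(\cdot,z)\wedge\varepsilon)$. A minimum of superharmonic functions is superharmonic, so $\kappa_\varepsilon\ge0$. It has total mass one and is bounded by $D\varepsilon$. It remains to check that $\langle\kappa_\varepsilon,q\rangle\to0$ in probability. This is clear if $q$ is finitely supported. In the case of $a_v$, we have $0\le q\le\omega$, and $\E\omega(w)\to0$ as $w\to\infty$.
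\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1) and (2)]
Part (1) is Lemma~\ref{lem:rule} read modulo $1$. Together with Lemma~\ref{lem:chip}, it shows that $\Phi_*\mu$ is invariant under translation by each $[v]$. By Lemma~\ref{lem:dense}, it is Haar measure. (This way of recognizing Haar measure is used in \cite{LS}.)
\end{proof}

\section{Consequences and Special Cases}\label{sec:cases}

In this section we assume Theorem~\ref{thm:A}. Nothing here is needed for its proof.

\subsection{The Rotor-Routing Operators}

\begin{cor}
Up to null sets, the operators $a_v$ are invertible and commute. They generate an ergodic action with pure point spectrum. Property (1) of Theorem~\ref{thm:A} determines $\Phi$ up to translation.
\end{cor}
\begin{proof}
The action is isomorphic to translation of a compact abelian group by a dense subgroup. If $\Psi$ also has property (1), then $\Psi-\Phi$ is invariant under every $a_v$, and so it is constant.
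\end{proof}

In particular, the torsor depends only on the ribbon structure. No root is needed.

\subsection{Cayley Graphs}

Let $s_1,\dots,s_d\neq1$ generate a group $\Gamma$ that is not virtually $\Z^k$ with $k\le2$. Let $G$ have edges $v\to vs_i$, ordered by $i$ at every vertex. Then $G$ is admissible and unimodular. Since $\partial\rho$ is the divergence of a bounded stationary flow, mass transport gives $\E_\mu\partial\rho=0$. Hence $X=S(G)$, and the torsor is a group.

\begin{cor}
In this setting, $\Phi$ is a $\Gamma$-equivariant isomorphism from $(\For(G),\mu)$ to $S(G)$ with Haar measure. Up to null sets, the forests thus form a compact abelian group, on which $\Gamma$ acts by automorphisms and rotor-routing acts by translations.
\end{cor}

If no nonempty product of the $s_i$ equals $1$, then every choice of rotors is a forest and $\mu$ is a product measure. In this case $\Phi$ is an explicit isomorphism from the Bernoulli shift on $d$ equally likely symbols onto $S(G)$. It differs from the map in Theorem~\ref{thm:B}, and it does not require the Green function to be square summable.

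\section{Characterizing the Action of a Chip on a Pair of Forests}\label{sec:pair}

\subsection{Pairs with the Same Image}

Disintegrate $\mu=\int_X\mu_x\,dx$ over $\Phi$, and let
\[\lambda:=\int_X\mu_x\otimes\mu_x\,dx.\]
Part (3) of Theorem~\ref{thm:A} is equivalent to the statement that $\rho=\rho'$ for $\lambda$-almost every pair $(\rho,\rho')$. The construction of $\lambda$ is isomorphism-invariant and ignores the root, so $(G,o,\rho,\rho')$ is unimodular.

For such a pair, $u_\rho-u_{\rho'}$ is integer valued. Put
\[h:=\rho,\qquad h':=\rho'+d(u_\rho-u_{\rho'}),\qquad n:=h'-h,\qquad N:=h\vee h'.\]
The functions $h,h'$ have the rotors of $\rho,\rho'$, and $\partial h=\partial h'$. Let $A_+=\{n>0\}$ and $A_-=\{n<0\}$. Adding the same function $dq$ to $h$ and $h'$ changes nothing below. Thus exchanging the two forests exchanges the two signs, and each statement has a mirror image.

We use two kinds of \emph{moves} on pairs. Each replaces $(h,h')$ by $(h+\tau,h'+\tau')$.
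\begin{itemize}
\item A \emph{chip move} applies $a_v$ to both forests. Here $\tau,\tau'$ are the two odometers.
\item A \emph{finite move} applies a patch to each forest. Here $\tau,\tau'$ are finitely supported, and we require $\partial(h+\tau)=\partial(h'+\tau')$.
\end{itemize}
There are countably many moves.

\begin{lemma}\label{lem:moves}
Chip moves preserve $\lambda$. A finite move is a $\lambda$-preserving bijection from its domain onto its image. Almost surely, a move replaces $n$ by $n+\tau'-\tau$.
\end{lemma}
\begin{proof}
The function $b$ of Lemma~\ref{lem:rule} is the same for both forests. This gives the formula for $n$. It also shows that both operations translate $\Phi$ by the same element $s\in S(G)$. By uniqueness of disintegration, each operation sends $\mu_x$ to $\mu_{x+s}$ for almost every $x$, where for a patch we restrict these measures to its domain and image. Take products and integrate over $x$.
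\end{proof}

\begin{lemma}\label{lem:max}
Almost surely $\partial N=\partial h$. Consequently, $\rho'$-rays starting in $A_+$ stay in $A_+$, and $\rho$-rays starting in $A_-$ stay in $A_-$.
\end{lemma}
\begin{proof}
At every vertex, $N$ agrees with $h$ or with $h'$. So \eqref{eq:mono} gives $\partial N\le\partial h$. Now $\partial N-\partial h$ is the divergence of the flow that sends one unit from $v$ to $v^j$ whenever $h(v)<j\le N(v)$. The root sends out $n_+(o)$ units, which is integrable. By mass transport, the divergence has mean zero, and therefore it vanishes.

By the sentence following \eqref{eq:mono}, none of these units enters a vertex where $N=h$. The $\rho'$-rotor at a vertex of $A_+$ carries such a unit, so its head is in $A_+$. The other statement is the mirror image.
\end{proof}

\begin{lemma}\label{lem:signs}
Almost surely, either $n=0$ or both $A_+$ and $A_-$ are nonempty.
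\end{lemma}
\begin{proof}
Put $H_\rho(z)=\rho(z)/d_z-u_\rho(z)$, so that $n(z)/d_z=H_{\rho'}(z)-H_\rho(z)$. Let $I$ be the event that $n\ge0$ everywhere. By mass transport,
\[\E\bigl[1_I\,n(o)/d_o\bigr]=\E\Bigl[1_I\sum_zp_k(o,z)\bigl(H_{\rho'}(z)-H_\rho(z)\bigr)\Bigr].\]
Given $(G,o)$, the sum is a difference of two identically distributed variables. By Lemmas~\ref{lem:green} and~\ref{lem:var}, each has variance at most $C\|p_k(o,\cdot)\|_{6/5}^2$. So the right side tends to zero, and $n=0$ on $I$. The event $n\le0$ is symmetric.
\end{proof}

\subsection{Characterization of a Chip Move}

\begin{defn}
A \emph{circulation} is a finitely supported integer function $\tau$ with $0\le\tau\le n_+$ and $\partial(h+\tau)=\partial h$. It \emph{saturates} $z$ if $\tau(z)=n_+(z)$. Let $K\subseteq A_+$ be the set of vertices that no circulation saturates.
\end{defn}

If $\sigma$ and $\tau$ are circulations, then so is $\sigma\vee\tau$. Indeed, $\partial(h+\sigma\vee\tau)-\partial h$ is nonpositive by \eqref{eq:mono}, and it is finitely supported with sum zero.

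Fix $v$. We compare the walks from $v$ in $h$, $h'$, and $N$. Let their odometers be $\omega$, $\omega'$, and $t$, and let $(N_i,z_i)$ be the states of the third walk.

The walk in $h$ begins with its tour from $z_0=v$ under $N$. If this tour is finite, then by Lemma~\ref{lem:tour} it ends at $z_0$, with the rotor there agreeing with that of $N$. The next step therefore copies the step from $z_0$ to $z_1$. After it, the configuration is at most $N_1$ and has the same $\partial$ as $N_1$. The walk continues with its tour from $z_1$ under $N_1$, and so on. We say that $h$ \emph{follows} if all these tours are finite. We say that $h$ is \emph{absorbed at time $i$} if the tour from $z_i$ is infinite, in which case $h+\omega\le N_i$. The same terms apply to $h'$.

A superscript $1$ will refer to the pair after the chip move.

\begin{thm}\label{thm:description}
The following statements and their mirror images hold almost surely.
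\begin{enumerate}
\item At least one of $h$ and $h'$ follows.
\item If $h$ is absorbed, then $K\ne\emptyset$.
\item If $h$ follows, then $h+\omega=N+t$ on $\supp t$. Moreover,
\[A_+^1\subseteq A_+\setminus\supp t,\qquad A_+^1\cap\supp\omega'=\emptyset,\qquad K^1=K.\]
\end{enumerate}
\end{thm}
\begin{proof}
If both are absorbed, then $N^1=(h+\omega)\vee(h'+\omega')$ lies between $N$ and some $N_i$. Hence $\partial N^1-\partial N$ has sum zero. But Lemma~\ref{lem:max}, applied before and after the move, says that this difference is $\delta_v$. This proves (1).

Suppose that the tours of $h$ from $z_0,\dots,z_i$ are finite, and let $\tau_i$ count the steps taken in them. Once the tour from $z_j$ has ended, the configuration agrees at $z_j$ with that of the walk in $N$. The copied steps preserve this agreement, and later tours take no step at $z_j$. So the steps counted by $\tau_i$ are exactly those between $h$ and $h+\tau_i$, and $h+\tau_i\le N$. As the tours are closed walks, $\tau_i$ is a circulation saturating $z_0,\dots,z_i$. For the same reason, the tour from $z_{i+1}$ coincides with the tour of $h+\tau_i$ from $z_{i+1}$ under $N$. Put $\tau_{-1}=0$.

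If some circulation $\sigma$ saturates $z_{i+1}$, then by Lemma~\ref{lem:tour} this next tour stays below $h+\sigma\vee\tau_i$, so it is finite. This proves (2).

Now suppose that $h$ follows, and let $\tau_\infty=\lim\tau_i$. Then $\omega=\tau_\infty+t$, and $\tau_\infty=n_+$ on $\supp t$. Whether or not $h'$ follows, we have $\omega'\le n_-+t$. Hence $n^1=n+\omega'-\omega$ is nonpositive on $\supp t$ and outside $A_+$. On $A_+\setminus\supp t$, we have $\omega'=0$ and $n^1=n-\tau_\infty$. Therefore
\[n_+^1=n_+-\tau_\infty,\qquad\text{and}\qquad h+\omega=h+\tau_\infty\ \text{ on }A_+^1.\]
This proves everything except $K^1=K$.

On any finite set, $\tau_i=\tau_\infty$ for large $i$. If $\sigma$ is a circulation of the new pair saturating $z$, then $\tau_i+\sigma$ is one of the old pair saturating $z$, for large $i$. Conversely, let $\sigma$ be a circulation of the old pair saturating $z$. Then $(\sigma-\tau_\infty)_+$ equals $\sigma\vee\tau_i-\tau_i$ for large $i$, so it is a circulation of the new pair saturating $z$.
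\end{proof}

\section{A Proof of Simple Transitivity}\label{sec:proof}

\subsection{Technical Lemmas}

Chip moves preserve $\lambda$. So a property holds almost surely provided that it holds almost surely after a fixed chip move. We also use that $\supp\omega$ is closed under the rotors of $\rho^1=a_v\rho$, since these record last exits. Likewise, $\supp\omega'$ is closed under the rotors of $\rho'^{\,1}=a_v\rho'$.

\begin{lemma}\label{lem:K}
Almost surely, $A_+\ne\emptyset$ implies $K\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $J$ be the event $K=\emptyset$. By Theorem~\ref{thm:description}(2) and (3), the chip move at $v$ sends almost all of $J$ into $J\cap\{v\notin A_+\}$. Since it preserves $\lambda$, these two events have the same measure. This holds for every $v$.
\end{proof}

\begin{lemma}\label{lem:avoid}
Almost surely, $\rho$-rays starting in $A_+$ avoid $A_-$, and $\rho'$-rays starting in $A_-$ avoid $A_+$.
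\end{lemma}
\begin{proof}
Make the chip move at $v$, and suppose that $v\in A_+^1$. Since $v\in\supp t$, Theorem~\ref{thm:description}(3) shows that $h$ does not follow. Hence $h'$ follows, and so $A_-^1\cap\supp\omega=\emptyset$. The $\rho^1$-ray from $v$ lies in $\supp\omega$. This proves the first statement, and the second is its mirror image.
\end{proof}

Let $U_+$ be the union of the $\rho$-rays starting in $A_+$. Let $U_-$ be the union of the $\rho'$-rays starting in $A_-$. The two forests agree wherever $n=0$. So by Lemmas~\ref{lem:max} and~\ref{lem:avoid}, \emph{each of $U_+$ and $U_-$ is closed under the rotors of both forests}.

\begin{lemma}\label{lem:disjoint}
Almost surely $U_+\cap U_-=\emptyset$.
\end{lemma}
\begin{proof}
Make the chip move at $v$. Suppose that $v\in A_+^1$, and that the $\rho^1$-ray from $v$ meets the $\rho'^{\,1}$-ray $R$ from some $w\in A_-^1$. It suffices to show that this has probability zero.

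As in the last proof, $h$ is absorbed at some time $i$, and $h'$ follows. Put $Z=\{z_0,\dots,z_{i-1}\}$. We have $h+\omega\le N_i$, while $h'+\omega'\le N+t$ with equality on $\supp t$. Hence
\begin{equation}\label{eq:supports}
\supp\omega\subseteq A_+\cup Z,\qquad\supp\omega'\subseteq A_-\cup\supp t\subseteq A_-\cup A_+^1\cup Z.
\end{equation}
Also $w\in A_-$, by the mirror image of Theorem~\ref{thm:description}(3).

By Lemma~\ref{lem:avoid} for the new pair, the ray from $v$ avoids $A_-^1$, and $R$ avoids $A_+^1$. So $n^1=0$ at any common vertex, and the two rays coincide after they meet. Thus a tail of $R$ lies in $\supp\omega\setminus Z$, and hence in $A_+\setminus(A_+^1\cup Z)$. By \eqref{eq:supports}, this tail avoids $\supp\omega'$. Since $\supp\omega'$ is closed under the rotors of $\rho'^{\,1}$, all of $R$ avoids it.

Therefore $R$ was already the $\rho'$-ray from $w$ before the move. It starts in $A_-$ and meets $A_+$, contrary to Lemma~\ref{lem:avoid} for the old pair.
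\end{proof}

\subsection{Proving the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}(3)]
Suppose that $\rho\ne\rho'$ with positive probability. By Lemmas~\ref{lem:signs} and~\ref{lem:K}, both $A_-$ and $K$ are nonempty with positive probability. By Lemma~\ref{lem:average}, we can fix a typical graph $G$ for which a directed path from $A_-$ to $K$ exists with positive $\lambda$-probability.

There are countably many moves, so by Lemma~\ref{lem:moves} there is a set $\Omega$ of full $\lambda$-measure which is closed under all moves and on which all our almost sure statements hold. Among all pairs in $\Omega$ and all directed paths
\[y_0\to y_1\to\dots\to y_r\qquad\text{with }y_0\in U_-\text{ and }y_r\in K,\]
choose a pair and a path with $r$ minimal. Since $K\subseteq U_+$, Lemma~\ref{lem:disjoint} gives $r\ge1$. By minimality, none of $y_1,\dots,y_r$ lies in $U_-$. Note that $n(y_0)\le0$, so $N(y_0)=h(y_0)$. Consider the tour of $h'$ from $y_0$ under $N$.

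\medskip
\noindent\textbf{Case 1.} The tour is finite.

Let $\tau$ be its odometer, which is zero exactly when $n(y_0)=0$. Then $0\le\tau\le n_-$ and $\partial(h'+\tau)=\partial h$. Let $y_j$ be the first vertex of the path in $U_+$. The vertices $y_1,\dots,y_{j-1}$ lie outside $U_+\cup U_-$, so $h'+\tau=h$ on $Y=\{y_0,\dots,y_{j-1}\}$. Choose $\theta$ supported on $Y$ so that the rotors of $h+\theta$ on $Y$ point along the path. We claim that
\[(h,h')\longmapsto(h+\theta,\ h'+\tau+\theta)\]
is a finite move.

The two new functions have the same $\partial$, because $h$ and $h'+\tau$ agree on $Y$. No rotor in $U_+$ has changed. In both new configurations, every changed vertex leads to $y_j$. This is clear on $Y$, and the last exits of the tour lead from $\supp\tau$ to $y_0$. From $y_j$, the rotors follow an old ray inside $U_+$. So neither configuration has a cycle, and the claim holds.

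The move replaces $n$ by $n+\tau$, so $A_+$ and $U_+$ are unchanged. We show that $y_0$ lies in the new $U_-$.

If $\tau=0$, then some $\rho'$-ray from $A_-$ reaches $y_0$. Before doing so it lies in $U_-\setminus\{y_0\}$, where nothing has changed.

If $\tau\ne0$, then the rotors of $h'+\tau$ contain a cycle through $y_0$ inside $\supp\tau$. This is not a cycle of the forest $\rho$. So it contains a vertex $z$ at which $h'+\tau<h$. Then $z$ lies in the new $A_-$, and its new $\rho'$-ray reaches $y_0$.

In either case, $y_j$ lies in both $U_-$ and $U_+$ after the move. This contradicts Lemma~\ref{lem:disjoint}.

\medskip
\noindent\textbf{Case 2.} The tour is infinite.

Make the chip move at $y_0$. Then $h'$ is absorbed at time $0$, so $h$ follows. By Theorem~\ref{thm:description}, $K$ is unchanged, and on $\supp t$ we have
\[h+\omega=N+t>N\ge h'+\omega'.\]
Thus $\supp t\subseteq A_-^1$. In particular $y_0\in U_-^1$, so the same path is a minimal one for the new pair. By minimality, $y_1\notin\supp t$. The $\rho$-rotor at $y_0$ has therefore advanced by $t(y_0)\ge1$ steps, none of which pointed to $y_1$.

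Case 1 is impossible for the new pair as well, so we may repeat this operation. After $d_{y_0}$ repetitions, the $\rho$-rotor at $y_0$ has made a full turn without ever pointing to $y_1$. This is a contradiction.

\medskip
Hence $\rho=\rho'$ almost surely. Almost every $\mu_x$ is therefore a point mass, and $\Phi$ is one-to-one on a set of full measure.
\end{proof}

\section{Injectivity of the Homoclinic Map}\label{sec:B}

We now use the notation of Theorem~\ref{thm:B}, and put $u_y=(y-\frac{d-1}2)\xi$. This series converges in $L^2$, and $u_yf=y-\frac{d-1}2$. A \emph{descendant} of $v$ is an element $vs_{i_1}\cdots s_{i_k}$ with $k\ge0$. By assumption, descent is a partial order. We will use that if $Y$ is uniform on $\{0,\dots,d-1\}$, then $\lfloor(Y+a)/d\rfloor$ is nondecreasing in $a\in\Z$ and has mean $a/d$.

\begin{lemma}\label{lem:carry}
For each $v$ there is a measure-preserving map $y\mapsto y^1$ such that $y^1(v)\equiv y(v)+1\pmod d$ and $u_{y^1}=u_y+\delta_v\xi-q$. Here $q$ is integer valued and supported on the descendants of $v$.
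\end{lemma}
\begin{proof}
We add a chip at $v$ and carry. For finite $\Lambda\ni v$, put $q_\Lambda=0$ and $y_\Lambda=y$ outside $\Lambda$. On $\Lambda$, define them in order of descent by division with remainder:
\[y(w)+\delta_v(w)+\sum_i\epsilon_iq_\Lambda(ws_i^{-1})=d\,q_\Lambda(w)+y_\Lambda(w).\]
The map $y\mapsto y_\Lambda$ is a triangular bijection, so it preserves measure. The function $q_\Lambda$ is supported on descendants of $v$.

Let $d\gamma_\Lambda(w)$ be the probability that the random walk from $v$ with uniform steps $s_i$ visits $w$ before leaving $\Lambda$. On $\Lambda$ we have $d\gamma_\Lambda(w)=\delta_v(w)+\sum_i\gamma_\Lambda(ws_i^{-1})$. Since $y(w)$ is independent of the incoming carries, induction gives
\[\E|q_\Lambda|\le\gamma_\Lambda,\qquad\E|q_{\Lambda'}-q_\Lambda|\le\gamma_{\Lambda'}-\gamma_\Lambda\quad\text{for }\Lambda\subseteq\Lambda'.\]
So $q_\Lambda$ and $y_\Lambda$ converge coordinatewise in probability, say to $q$ and $y^1$. All the $y_\Lambda$ have the law of $y$. Hence so does $y^1$, and $u_{y_\Lambda}(z)\to u_{y^1}(z)$ in $L^2$.

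Finally, $y_\Lambda=y+\delta_v-q_\Lambda f-b_\Lambda$, where $b_\Lambda$ records the carries that leave $\Lambda$. It is supported outside $\Lambda$, and $\E\|b_\Lambda\|_1\le1$ by the first bound above. Thus
\[u_{y_\Lambda}=u_y+\delta_v\xi-q_\Lambda-b_\Lambda\xi.\]
Each coordinate of the last term tends to zero in $L^1$, because $\xi$ tends to zero at infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The proof of Lemma~\ref{lem:dense}, with $g(v,z)$ replaced by $\xi(v^{-1}z)$, shows that the points $\delta_v\xi\bmod1$ generate a dense subgroup of $\{x:xf=0\}$. So the image measure is Haar measure on a coset, by Lemma~\ref{lem:carry}.

Let $y,y'$ be conditionally independent given their common image, and put $m=u_y-u_{y'}$. This is a stationary, square integrable, integer-valued field with $mf=y-y'$. We must show that $m=0$. Since $0\le y'<d$, we have
\[m(v)=\Bigl\lfloor\frac{y(v)+\sigma(v)}d\Bigr\rfloor,\qquad\text{where }\sigma(v):=\sum_i\epsilon_im(vs_i^{-1}).\]

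Let $\mathcal F_v$ be generated by the $m(w)$ with $w$ not a descendant of $v$. As in Lemma~\ref{lem:moves}, applying Lemma~\ref{lem:carry} to both $y$ and $y'$ preserves their joint law. This operation fixes the generators of $\mathcal F_v$ and adds one to $y(v)$ modulo $d$. So $y(v)$ is uniform and independent of $\mathcal F_v$.

The variable $\sigma(v)$ is $\mathcal F_v$-measurable, and $m(v)$ is the floor or ceiling of $\sigma(v)/d$. It follows that
\[\beta(v):=m(v)-\sigma(v)/d\qquad\text{and}\qquad\alpha(v):=|m(v)|-|\sigma(v)|/d\]
have conditional mean zero given $\mathcal F_v$, and that $\alpha(v)^2=\beta(v)^2$. If $v\neq w$, we may assume that $w$ is not a descendant of $v$. Then $\alpha(w)$ and $\beta(w)$ are $\mathcal F_v$-measurable. So $(\alpha(v))_v$ and $(\beta(v))_v$ are orthogonal families with the same norms. Moreover, $\E|\sigma(v)|=d\,\E|m(v)|$, which forces equality in the triangle inequality:
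\[|\sigma(v)|=\sum_i|m(vs_i^{-1})|.\]

Identify a random variable $Z$ with the stationary field $Z(v)$ of its translates. Define contractions on $L^2$ by
\[PZ=\frac1d\sum_iZ(s_i^{-1}),\qquad P_\epsilon Z=\frac1d\sum_i\epsilon_iZ(s_i^{-1}).\]
We have shown that $(I-P)|m|=\alpha$ and $(I-P_\epsilon)m=\beta$. Let $M_k(x)=\frac1k\sum_{j<k}x^j$, and write $1-M_k(x)=Q_k(x)(1-x)$. The polynomial $Q_k$ has nonnegative coefficients. So the coefficient of each translate in $Q_k(P_\epsilon)$ is at most that in $Q_k(P)$ in absolute value. By orthogonality,
\[\bigl\|m-M_k(P_\epsilon)m\bigr\|_2=\|Q_k(P_\epsilon)\beta\|_2\le\|Q_k(P)\alpha\|_2=\bigl\||m|-M_k(P)|m|\bigr\|_2.\]

We now apply the mean ergodic theorem to both sides. As $P_\epsilon$ is an average of unitaries, a function of $y$ fixed by $P_\epsilon$ is fixed by each of them. It is then invariant under the shift by $s_1^2$, which has infinite order, so it is constant. Since $u_y$ has mean zero, $M_k(P_\epsilon)u_y\to0$. The same holds for $u_{y'}$, so the left side tends to $\|m\|_2$. The right side tends to the distance from $|m|$ to the fixed space of $P$, which contains the constants. Therefore
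\[\|m\|_2^2\le\|m\|_2^2-(\E|m|)^2.\]
Hence $m=0$ and $y=y'$.
\end{proof}

\section{Open Questions}\label{sec:open}

Our proof uses transience throughout, so it does not apply to the square lattice. There one should use differences of Green functions, and the natural target is the sandpile group modulo constants.

\begin{open}
Does rotor-routing make the uniform spanning tree of $\Z^2$ a torsor for $S(\Z^2)/\T$?
\end{open}

The definition of $\Phi$ does not need unimodularity. Its most essential use in our argument is in Lemma~\ref{lem:max}.

\begin{open}
Does Theorem~\ref{thm:A} hold for every admissible ribbon graph?
\end{open}

Finally, rotor-routing depends on vertices, whereas the torsors of \cite{BBY,DMTY} do not.

\begin{open}
For which infinite regular matroids and circuit-cocircuit signatures does the Backman--Baker--Yuen action have a simply transitive infinite-volume limit?
\end{open}

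\end{document}
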